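\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm,bottom=3.4cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\e{\epsilon}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\O{{\mathcal O}}
\def\B{{\mathcal B}}
\def\U{{\mathcal U}}
\def\G{{\mathcal G}}
\def\L{{\mathcal L}}

\begin{document}

\title[Typical periodic optimization for $C^2$ potentials]{Typical periodic optimization for $C^2$ potentials on hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Yuan--Hunt and Hunt--Ott conjectures in the $C^2$ topology for all smooth Axiom A diffeomorphisms and flows, in every dimension. An open, dense and prevalent set of $C^2$ potentials has a unique maximizing measure, and this measure is supported on a periodic orbit. The same holds in $C^r$ for $2\le r<2+2\alpha$, where $\alpha\in(0,1]$ is the pinching constant of the system. For every finite $r\ge2$, we show that the maximizing measure of almost every $C^r$ potential is carried by a minimal subshift whose complexity satisfies $\liminf p(n)/n<\infty$.
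\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Markov partitions reduce many problems on hyperbolic systems to problems on shift spaces. One such problem is to describe the invariant measures that maximize the integral of a potential. On a countable Markov shift these measures need not exist. Velozo \cite{v} proved that they do exist, for a large class of potentials, when measures escaping to infinity stay away from the maximum. He lists the description of their dynamics and support among the natural questions of the subject.

The expected answer is that the support is typically a periodic orbit. Hunt and Ott \cite{ho} conjectured this for smooth potentials that are typical in the sense of measure. Yuan and Hunt \cite[Conjecture 1.1]{yh} conjectured it for topologically generic smooth potentials over any Axiom A or uniformly expanding system. We refer to \cite{bo} for a survey.

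Much is known in low regularity. After work of Contreras--Lopes--Thieullen \cite{clt}, Bressaud--Quas \cite{bq} and Morris \cite{mo1}, among others, Contreras \cite{co} proved that generic Lipschitz potentials over expanding maps are maximized by periodic orbits. Huang, Lian, Ma, Xu and Zhang \cite{h1,h2} treated H\"older and $C^1$ potentials over Axiom A systems, and Garibaldi and Gomes \cite{gg} obtained a density theorem on countable Markov shifts. Prevalence was proved on the full shift for very strong moduli of continuity in \cite{bz,dlz}. Hao, Koval and Li \cite{hkl} recently proved it for Lipschitz potentials on subshifts of finite type.

These results do not reach $C^2$ potentials, which form a very thin subspace of the H\"older potentials on the coding. The difficulty is that a $C^2$-small perturbation supported in a ball of radius $\delta$ has size at most $\delta^2$. The closest earlier work is due to Gao, Shen and Zhang \cite{gsz}. They proved typical periodic optimization in every class $C^r$ for expanding circle maps that are real analytic or generic, by an argument that relies on dimension one. Here we treat all Axiom A systems, with no genericity assumption on the system and no restriction on the dimension.

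\subsection{Statements of the main results}
Let $T$ be a $C^2$ diffeomorphism of a closed manifold $M$. For a continuous potential $\phi:M\to\R$ put $\beta(\phi)=\sup_\nu\int\phi\,d\nu$, where $\nu$ runs over the invariant probability measures. A measure attaining the supremum is \emph{maximizing}. We say that $\phi$ is \emph{locked} if there is a periodic orbit whose invariant measure is the unique maximizing measure of $\phi+h$ for all $h$ with small enough Lipschitz constant.

A Borel subset $E$ of a Banach space is \emph{prevalent} if there is a compactly supported probability measure $\P$ such that, for every $\phi$, we have $\phi+\psi\in E$ for $\P$-almost every $\psi$. Prevalent sets are dense \cite{hsy}.

On a hyperbolic set $X$ there are constants $C>0$ and $0<\lambda\le\Lambda$ such that
\begin{equation}\label{rates}
\|DT^n|_{E^s}\|,\ \|DT^{-n}|_{E^u}\|\le Ce^{-\lambda n},\qquad \|DT^{\pm n}\|\le Ce^{\Lambda n}\qquad(n\ge0).
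\end{equation}
The \emph{pinching constant} $\alpha(X)\in(0,1]$ is the supremum of $\lambda/\Lambda$ over all such constants. Throughout the article, $r$ is a real number.

\subsubsection{Axiom A diffeomorphisms}
Our main result is the following.

\begin{theorem}\label{thm:A}
Let $T$ be a $C^2$ Axiom A diffeomorphism of a closed manifold $M$, with non-wandering set $\Omega$. Then the locked potentials form an open, dense and prevalent subset of $C^2(M)$. The same holds in $C^r(M)$ whenever $2\le r<2+2\alpha(\Omega)$.
\end{theorem}

\subsubsection{Arbitrary diffeomorphisms and higher regularity}
Hyperbolicity is only needed on the support of the maximizing measure, and part of the argument works for every finite $r$. We write $p(n)$ for the number of words of length $n$ in a subshift.

\begin{theorem}\label{thm:B}
Let $M$ be a closed manifold and $2\le r<\infty$. There is a compactly supported probability measure $\P$ on $C^r(M)$ with the following property. For every $C^2$ diffeomorphism $T$, every $\phi\in C^2(M)$ and $\P$-almost every $\psi$, the potential $\phi+\psi$ has a unique maximizing measure. If the support $X$ of this measure is a hyperbolic set, then:
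\begin{enumerate}
\item $X$ is conjugate to a minimal, uniquely ergodic subshift with $\liminf_{n\to\infty}p(n)/n<\infty$.
\item If $r<2+2\alpha(X)$, then $X$ is a periodic orbit and $\phi+\psi$ is locked.
\end{enumerate}
\end{theorem}

Part (1) confirms, for Axiom A diffeomorphisms and every finite $r\ge2$, the prediction in \cite{bo} that typical maximizing measures have low complexity. We do not prove periodicity when $r\ge2+2\alpha(X)$. In particular, we do not settle the conjectures in the $C^\infty$ topology.

\subsection{An application to flows}
The definitions above make sense for flows. Singularities count as periodic orbits, and the pinching constant is defined by (\ref{rates}) with real times.

\begin{theorem}\label{thm:C}
Let $(\theta_t)$ be a $C^\infty$ Axiom A flow on a closed manifold $M$, and let $\alpha$ be the pinching constant of the nonsingular part of its non-wandering set. If $2\le r<2+2\alpha$, then the locked potentials form an open, dense and prevalent subset of $C^r(M)$.
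\end{theorem}

For example, on any closed negatively curved manifold, a typical $C^2$ function on the unit tangent bundle is maximized by a single closed geodesic. If the curvature lies in $[-b^2,-a^2]$, then $\alpha\ge a/b$, so this also holds in $C^3$ when $b<2a$.

\subsection{The method}
Suppose that the support $X$ of the maximizing measure is infinite. A periodic orbit within distance $\delta$ of $X$ misses the maximum by at most about $\delta^{1+\alpha}$. If its points are $\delta^{1/\rho}$ apart, a $C^r$ perturbation can favour it by about $\delta^{r/\rho}$. We therefore need $r<\rho(1+\alpha)$. The closing arguments of \cite{co,h1} separate the points by a large multiple of $\delta$. This corresponds to $\rho=1$, for which the inequality never allows $r=2$.

We obtain every $\rho<2$. The new ingredient is an entropy inequality (Proposition \ref{prop:linear}). It shows that, for typical potentials and some arbitrarily small $\delta$, there are orbits within $\delta$ of $X$ with period $O(\log(1/\delta))$. We then cut such an orbit repeatedly at close pairs of points, as in \cite{h1}. Each cut at least halves the period and divides $\log(1/\delta)$ by less than two. Hence the process stops while $\delta$ is still small.

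\subsection{Organization of the article}
\begin{itemize}
\item Section \ref{sec:pre}: We fix notation and recall facts about hyperbolic sets and subshifts.
\item Section \ref{sec:random}: We construct $\P$ and prove three almost sure stability properties of the maximizing measure.
\item Section \ref{sec:loss}: We estimate the average of the potential on periodic orbits near $X$.
\item Section \ref{sec:rigid}: We prove the complexity bound and construct well separated periodic orbits.
\item Section \ref{sec:proof}: We prove Theorems \ref{thm:A} and \ref{thm:B}.
\item Section \ref{sec:flow}: We prove Theorem \ref{thm:C}.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
We embed $M$ in $\R^N$ and use the Euclidean distance. All measures on $M$ are probability measures, and $\nu(h)=\int h\,d\nu$. We put
$$W(\nu,\nu')=\sup\{\nu(h)-\nu'(h):h\text{ is $1$-Lipschitz}\}.$$
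Once a potential $F$ is fixed, the \emph{loss} of an invariant measure $\nu$ is $\ell(\nu)=\beta(F)-\nu(F)$. Birkhoff sums are denoted by $S_nF$, and $\nu_\O$ is the invariant measure on a periodic orbit $\O$. A set is \emph{within $\delta$ of} $X$ if each of its points is at distance at most $\delta$ from $X$. The letters $C$ and $c$ denote positive constants whose values may change.

\subsection{Hyperbolic sets}\label{sub:hyp}
In this section and in Sections \ref{sec:loss} and \ref{sec:rigid}, $T$ only needs to be a $C^2$ diffeomorphism from a neighbourhood of a compact invariant hyperbolic set $X$ onto its image. We do not assume that $X$ is locally maximal. There are $C>0$ and $\vartheta\in(0,1)$ such that the following standard facts hold for all small $\delta_0$ (see \cite[Sections 6.4 and 18.1]{kh}).
\begin{enumerate}
\item[(H1)] If two orbit segments near $X$ satisfy $|T^jx-T^jy|\le\delta\le\delta_0$ for $0\le j\le n$, then $|T^jx-T^jy|\le C\delta\,\vartheta^{\min(j,n-j)}$.
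\item[(H2)] If $\delta\le\delta_0$, every periodic $\delta$-pseudo-orbit within $\delta_0$ of $X$ is $C\delta$-shadowed by an orbit with the same, not necessarily minimal, period.
\item[(H3)] If $x,x'\in X$ and $|x-x'|\le\delta_0$, there is a point $z$ such that $|T^{-j}z-T^{-j}x|$ and $|T^jz-T^jx'|$ are at most $C\vartheta^j|x-x'|$ for all $j\ge0$.
\end{enumerate}

\subsection{Subshifts}\label{sub:shift}
Suppose that $X$ is a minimal hyperbolic set. By a theorem of Ma\~n\'e \cite{ma}, a compact metric space carrying a minimal expansive homeomorphism is totally disconnected. Fix a partition of $X$ into clopen sets of diameter at most $\delta_0$. The itinerary map identifies $X$ with a subshift.

Let $\L_n$ be the set of its words of length $n$, so that $p(n)=\#\L_n$. For $w\in\L_n$, let $[w]\subset X$ be the cylinder on the coordinates $0,\dots,n-1$. By (H1), points whose itineraries agree on $[-n,n]$ are $C\vartheta^n$-close. Since $T$ is Lipschitz, $[w]$ is at distance at least $e^{-Cn}$ from $X\setminus[w]$. Its indicator function therefore extends to an $e^{Cn}$-Lipschitz function on $M$.

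The \emph{Rauzy graph} $\G_m$ has vertex set $\L_{m-1}$ and edge set $\L_m$, each edge going from its prefix to its suffix. It is strongly connected. A closed walk $\Gamma$ in $\G_m$ spells a periodic sequence all of whose words of length $m$ lie in $\L_m$. We write $\mathrm{fr}_\Gamma(w)$ for the frequency of $w$ in that sequence, and $g(m)$ for the least length of a closed walk in $\G_m$.

\begin{remark}\label{rem:walk}
Let $\Gamma$ be a closed walk in $\G_m$, with $m$ large. For each position $i$ choose $x_i\in X$ whose itinerary agrees, on the coordinates $|j|<m/2$, with the $i$-th shift of the sequence spelled by $\Gamma$. These points form a periodic $C\vartheta^{m/2}$-pseudo-orbit. By (H2) it is $C\vartheta^{m/2}$-shadowed by a periodic orbit $\O_\Gamma$, whose period divides the length of $\Gamma$.
\end{remark}

The next lemma and its proof are due to Bressaud and Quas \cite{bq}.

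\begin{lemma}\label{lem:bq}
$\log g(m)=o(m)$.
\end{lemma}
\begin{proof}
Consider the graph on $\L_m$ with an edge $w\to w'$ when $ww'\in\L_{2m}$. Let $q+1$ be the length of its shortest cycle, so that $g(m)\le(q+1)m$. We may assume $q\ge1$.

A path with $q$ vertices has no repeated vertex, and it is determined by its set of vertices. Indeed, if two orderings of the same set were paths, some edge $w\to w'$ of the first would have $w'$ before $w$ in the second. This would give a cycle of length at most $q$. With $h_0$ the topological entropy of $X$, it follows that
$$e^{h_0qm}\le p(qm)\le\binom{p(m)}{q}\le\Big(\frac{e\,p(m)}{q}\Big)^q.$$
Hence $q\le e\,p(m)e^{-h_0m}=e^{o(m)}$.
\end{proof}

\section{Random potentials}\label{sec:random}

In this section we define a random $C^r$ perturbation and show that it almost surely makes the maximizing measure stable. The results apply to diffeomorphisms and to flows. Prevalent uniqueness of maximizing measures is due to Morris \cite{mo2}. Our quantitative versions are in the spirit of the isolation lemma of \cite{mvv} and the gap estimates of \cite{bz,dlz}.

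\subsection{The measure $\P$}
For $k\ge1$, let $\B_k$ be a finite family of smooth functions $\chi:M\to[0,1]$ with the following properties.
\begin{enumerate}
\item[(B1)] $\#\B_k\le Ce^{Nk}$, every ball of radius $e^{-k}$ meets at most $C$ of the supports, and $\|\chi\|_{C^j}\le C_je^{jk}$ for all $j$.
\item[(B2)] $\B_k$ contains a partition of unity $\U_k$ whose supports have diameter at most $e^{-k}$.
\end{enumerate}
For diffeomorphisms we take $\B_k=\U_k$, obtained by rescaling a lattice-invariant partition of unity on $\R^N$ and restricting it to $M$. For flows we will add further functions.

Let $\xi_\chi$, for $k\ge1$ and $\chi\in\B_k$, be independent exponential random variables of mean one. Define
$$\psi=\sum_{k\ge1}a_k\sum_{\chi\in\B_k}\xi_\chi\chi,\qquad a_k=k^{-3}e^{-rk}.$$
By the Borel--Cantelli lemma, almost surely $\max_{\B_k}\xi_\chi=O(k)$. By (B1), the $k$-th term then has $C^r$ norm $O(k^{-2})$. So $\psi$ lies in the closure of $C^\infty(M)$ in $C^r(M)$. This space is separable, so the law of $\psi$ gives positive measure to some compact set. Let $\P$ be its normalized restriction to that set. Every almost sure property of $\psi$ holds $\P$-almost everywhere.

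Fix $\phi\in C^2(M)$ and put $F=\phi+\psi$. Given $\chi\in\B_k$, we will condition on all variables except $\xi_\chi$ and write
$$F=F_0+t\chi,\qquad t=a_k\xi_\chi,\qquad B(t)=\beta(F_0+t\chi).$$
The function $B$ is convex on $\R$, with slopes in $[0,1]$. If $\mu$ maximizes $F_0+t\chi$, then $\mu(\chi)$ lies between the one-sided derivatives $B'_-(t)$ and $B'_+(t)$.

\subsection{Stability of the maximizing measure}

\begin{lemma}\label{lem:stable}
There is $\kappa>0$ such that, almost surely, $F$ has a unique maximizing measure $\mu$, and there is $C>0$ with $W(\nu,\mu)\le C\ell(\nu)^\kappa$ for all invariant $\nu$.
\end{lemma}
\begin{proof}
The second derivative $B''$ is a measure of mass at most one. Put $A_k=e^{(r+N+1)k}$. By the Hardy--Littlewood maximal inequality,
\begin{equation}\label{max}
B''([t-s,t+s])\le A_ks\quad\text{for all }s>0
\end{equation}
holds outside a set of $t$ of Lebesgue measure at most $C/A_k$. The density of $t$ is at most $1/a_k$, and $\sum_k\#\B_k/(a_kA_k)<\infty$. So almost surely (\ref{max}) holds for all large $k$ and all $\chi\in\B_k$.

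Let $\mu$ be maximizing and $\nu$ invariant. By (\ref{max}),
$$\nu(F)\pm s\nu(\chi)\le B(t\pm s)\le\beta(F)\pm s\mu(\chi)+A_ks^2.$$
Optimizing in $s$ gives $|\nu(\chi)-\mu(\chi)|\le2\sqrt{A_k\ell(\nu)}$. Up to an additive constant, a $1$-Lipschitz function is uniformly $e^{-k}$-close to a combination of $\U_k$ with bounded coefficients. Hence
$$W(\nu,\mu)\le2e^{-k}+Ce^{Nk}\sqrt{A_k\ell(\nu)}$$
for all large $k$. If $\ell(\nu)=0$, this gives $\nu=\mu$. If $\ell(\nu)$ is small and positive, take $k$ to be a small multiple of $\log(1/\ell(\nu))$. The remaining measures are covered by increasing $C$.
\end{proof}

The exponent $\kappa$ is poor. The next lemma gives a nearly optimal exponent for measures that miss a set of moderate $\mu$-measure.

\begin{lemma}\label{lem:avoid}
Let $\e>0$. Almost surely, the following holds for all large $k$. If $\chi\in\B_k$ and $\mu(\chi)\ge e^{-\e k}$, then every invariant $\nu$ with $\nu(\chi)=0$ satisfies $\ell(\nu)\ge e^{-(r+4\e)k}$.
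\end{lemma}
\begin{proof}
Put $\eta=e^{-\e k}$ and
$$\xi^*=\inf\{\xi\ge0:B'_+(a_k\xi)\ge\eta\}\in[0,\infty].$$
This number is independent of $\xi_\chi$. Call $\chi$ \emph{marginal} if $\xi^*\le\xi_\chi\le\xi^*+\eta^2$. Since the exponential law has no memory,
$$\mathrm{Prob}(\chi\text{ is marginal})\le\eta^2\,\mathrm{Prob}(\xi_\chi>\xi^*)\le\eta^2\,\mathrm{Prob}(\mu(\chi)\ge\eta)\le\eta\,\mathbb E[\mu(\chi)].$$
By (B1) we have $\sum_{\B_k}\chi\le C$, so these probabilities sum over $\B_k$ to at most $Ce^{-\e k}$. Hence, almost surely, no $\chi\in\B_k$ is marginal when $k$ is large.

If $\mu(\chi)\ge\eta$ and $\chi$ is not marginal, then $\xi_\chi>\xi^*+\eta^2$. So $B$ has slope at least $\eta$ on $[t-a_k\eta^2,t]$. If $\nu(\chi)=0$, it follows that
$$\nu(F)=\nu(F-a_k\eta^2\chi)\le B(t-a_k\eta^2)\le\beta(F)-a_k\eta^3.$$
Finally, $a_k\eta^3\ge e^{-(r+4\e)k}$ for large $k$.
\end{proof}

The last lemma of this section is a form of the locking phenomenon of \cite{yh,clt}. Compare also \cite[Section 2]{gsz}.

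\begin{lemma}\label{lem:lock}
Almost surely, if $\mu$ is supported on a hyperbolic periodic orbit, then $F$ is locked.
\end{lemma}
\begin{proof}
There are countably many hyperbolic periodic orbits, so we may fix one of them, $\O$. It has a neighbourhood $V$ in which every orbit segment follows $\O$ at distances decaying exponentially from both ends. If $h$ is $1$-Lipschitz, the sum (or integral) of $h-\nu_\O(h)$ along such a segment is therefore bounded independently of its length.

Fix a large $k$, and let $\zeta$ be the sum of the $\chi\in\U_k$ that vanish on $\O$. Then $\zeta=1$ outside the $e^{-k}$-neighbourhood of $\O$. Hence $\zeta=1$ on every orbit segment of length one that is not contained in $V$. Cut an orbit at integer times, and group the consecutive pieces that are contained in $V$. Birkhoff's theorem gives
$$W(\nu,\nu_\O)\le C\nu(\zeta)\quad\text{for all invariant }\nu.$$

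Let $\chi$ be a summand of $\zeta$. The set of $t$ for which $\nu_\O$ maximizes $F_0+t\chi$ is an interval, and almost surely $a_k\xi_\chi$ is not its right endpoint. So if $\nu_\O$ maximizes $F$, it also maximizes $F+s\chi$ for some $s>0$. This says that $\ell(\nu)\ge s\nu(\chi)$ for all invariant $\nu$. Summing over the finitely many $\chi$, we get $\ell(\nu)\ge cW(\nu,\nu_\O)$. Thus $\nu_\O$ is the unique maximizing measure of $F+h$ whenever $h$ has Lipschitz constant less than $c$.
\end{proof}

\section{The loss of nearby periodic orbits}\label{sec:loss}

In this section $X$ is a hyperbolic set and $\mu$ is an invariant measure with support $X$. We consider a $C^2$ function $G$, defined near $X$, such that
\begin{equation}\label{normal}
\mu(G)=0,\qquad\text{and}\qquad\nu_\O(G)\le0\ \text{ for all periodic orbits $\O$ near }X.
\end{equation}
The main example is $G=F-\beta(F)$, with $\mu$ maximizing for $F$. By (H1) and (H2), after decreasing $\delta_0$, every orbit segment $z,\dots,T^nz$ within $\delta_0$ of $X$ satisfies
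\begin{equation}\label{closing}
S_nG(z)\le C|T^nz-z|\qquad\text{if }|T^nz-z|\le\delta_0.
\end{equation}
We first recall a standard consequence.

\begin{lemma}\label{lem:bounded}
The sums $S_nG$ are uniformly bounded on $X$. In particular, $\nu(G)=0$ for every invariant measure $\nu$ on $X$.
\end{lemma}
\begin{proof}
Cover $X$ by $J$ sets of diameter at most $\delta_0$. Given an orbit segment in $X$, cut it at its last visit to a set containing its initial point, advance one step, and repeat. This gives at most $J$ segments to which (\ref{closing}) applies, and at most $J$ single steps. So $V=\sup_{n\ge0}S_nG$ is bounded on $X$.

We have $G\le V-V\circ T$, and both sides have integral zero. Equality therefore holds $\mu$-almost everywhere, and $|S_nG|\le\sup V$ almost everywhere. By continuity, this bound holds on all of $X$.
\end{proof}

The proof of the next estimate shows that the transfer function of $G$ is $C^{1+\gamma}$ on $X$ in the sense of Whitney. This is analogous to the regularity behind Mather's graph theorem \cite{mat}.

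\begin{proposition}\label{prop:loss}
Suppose that $X$ is minimal, and let $0<\gamma<\alpha(X)$. There is $C>0$ such that, for small $\delta$, every periodic orbit $\O$ within $\delta$ of $X$ satisfies $|\nu_\O(G)|\le C\delta^{1+\gamma}$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:bounded} and the Gottschalk--Hedlund theorem \cite[Section 2.9]{kh}, there is a continuous $U:X\to\R$ with $G=U\circ T-U$ on $X$.

\medskip\noindent
\textbf{Step 1} (a H\"older candidate for $dU$). Let $x_j=T^jx$ be an orbit in $X$, and let $b_j\in T^*_{x_j}M$ be a bounded sequence. By (\ref{rates}), the equation $\eta_{j+1}\circ DT_{x_j}-\eta_j=b_j$ has a unique bounded solution. At time zero it is
$$\eta_0|_{E^s}=-\sum_{j\ge0}b_j\circ DT^j,\qquad\eta_0|_{E^u}=\sum_{j<0}b_j\circ DT^j.$$
In particular, $|\eta_0|\le C\sum_je^{-\lambda|j|}|b_j|$. Taking $b_j=dG_{x_j}$, we obtain bounded covectors $\omega_x$, for $x\in X$, with
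\begin{equation}\label{omega}
\omega_{Tx}\circ DT_x-\omega_x=dG_x.
\end{equation}
We regard $\omega_x$ as a linear form on $\R^N$ vanishing on the normal space to $M$ at $x$.

Let $y_j=T^jy$ be a second orbit in $X$, and let $\eta_j$ be the restriction of $\omega_{y_j}-\omega_{x_j}$ to $T_{x_j}M$. This sequence is bounded. Since $T$ and $G$ are $C^2$, subtracting the two instances of (\ref{omega}) gives
$$|\eta_{j+1}\circ DT_{x_j}-\eta_j|\le C|x_j-y_j|.$$
Choose the constants in (\ref{rates}), and $\Lambda'>\Lambda$, so that $\gamma\Lambda'<\lambda$. Then
$$|x_j-y_j|\le C\min\big(1,e^{\Lambda'|j|}|x-y|\big)\le Ce^{\gamma\Lambda'|j|}|x-y|^\gamma.$$
It follows that $|\eta_0|\le C|x-y|^\gamma$. The tangent spaces of $M$ vary in a Lipschitz way, so
\begin{equation}\label{holder}
|\omega_x-\omega_y|\le C|x-y|^\gamma\qquad(x,y\in X).
\end{equation}

For $x\in X$ and $y\in M$ near $x$, put $R(x,y)=\omega_x(y-x)$. Taylor's formula and (\ref{omega}) give
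\begin{equation}\label{taylor}
G(y)-G(x)=R(Tx,Ty)-R(x,y)+O(|x-y|^2).
\end{equation}

\medskip\noindent
\textbf{Step 2} (expansion of $U$). We claim that for nearby $x,x'\in X$,
\begin{equation}\label{whitney}
U(x')-U(x)=\omega_x(x'-x)+O(|x-x'|^{1+\gamma}).
\end{equation}
Let $z$ be given by (H3). By minimality, we can let $m,n\to\infty$ in such a way that $|T^nx'-T^{-m}x|\to0$. Then (\ref{closing}) gives $\sum_{j=-m}^{n-1}G(T^jz)\le o(1)$. On the other hand,
$$\sum_{j=-m}^{-1}G(T^jx)+\sum_{j=0}^{n-1}G(T^jx')=U(x)-U(x')+o(1).$$
Subtracting and passing to the limit, we get
$$\sum_{j<0}\big(G(T^jz)-G(T^jx)\big)+\sum_{j\ge0}\big(G(T^jz)-G(T^jx')\big)\le U(x')-U(x).$$
By (\ref{taylor}), the left side telescopes to $R(x,z)-R(x',z)+O(|x-x'|^2)$. By (\ref{holder}), this equals $\omega_x(x'-x)+O(|x-x'|^{1+\gamma})$. We have proved one of the two inequalities in (\ref{whitney}). The other follows by exchanging $x$ and $x'$ and using (\ref{holder}) again.

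\medskip\noindent
\textbf{Step 3} (summing over $\O$). Write $\O=(y_i)$, with cyclic indices, and choose $x_i\in X$ with $|x_i-y_i|\le\delta$. Then $|Tx_i-x_{i+1}|\le C\delta$. Put $u_i=U(x_i)+R(x_i,y_i)$. By (\ref{taylor}),
$$G(y_i)=U(Tx_i)+R(Tx_i,y_{i+1})-u_i+O(\delta^2).$$
By (\ref{holder}) and (\ref{whitney}), $U(Tx_i)+R(Tx_i,y_{i+1})=u_{i+1}+O(\delta^{1+\gamma})$. Averaging over $i$ proves the proposition.
\end{proof}

\section{Rigid minimal sets}\label{sec:rigid}

This section contains the combinatorial part of the proof. No potential appears in it.

\begin{definition}
A minimal hyperbolic set $X$ with an invariant measure $\mu$ is \emph{rigid} if there are $C,\kappa>0$ such that, for small $\delta$, every periodic orbit $\O$ within $\delta$ of $X$ satisfies $W(\nu_\O,\mu)\le C\delta^\kappa$.
\end{definition}

Throughout the section $X$ is rigid and infinite. We use the subshift and the graphs $\G_m$ of subsection \ref{sub:shift}.

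\subsection{Exact frequencies}
We first show that the approximate equality in the definition forces an exact one.

\begin{lemma}\label{lem:exact}
There is an integer $K\ge2$ such that, for all large $n$, every closed walk $\Gamma$ in $\G_{Kn}$ satisfies
$$\mathrm{fr}_\Gamma(w)=\mu[w]\qquad\text{for all }w\in\L_n.$$
Moreover, for every $\e>0$ and all small $\delta$, we have $\mu(B(x,\delta))\ge\delta^\e$ for all $x\in X$.
\end{lemma}
\begin{proof}
Let $w\in\L_n$, and let $\Gamma$ be a closed walk in $\G_m$ with $m\ge2n$. Let $h$ be an $e^{Cn}$-Lipschitz extension of the indicator of $[w]$. Then $\mathrm{fr}_\Gamma(w)$ is the average of $h$ along the pseudo-orbit of Remark \ref{rem:walk}. Comparing it with $\O_\Gamma$ and using rigidity, we get
$$|\mathrm{fr}_\Gamma(w)-\mu[w]|\le Ce^{Cn}\big(\vartheta^{m/2}+\vartheta^{\kappa m/2}\big).$$
So we can fix $K\ge2$ and $c>0$ such that, for large $n$,
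\begin{equation}\label{approx}
|\mathrm{fr}_\Gamma(w)-\mu[w]|\le e^{-cm}\qquad\text{whenever }m\ge Kn.
\end{equation}
Call a closed walk in $\G_m$ \emph{short} if its length is at most $e^{cm/3}$. Distinct fractions with denominators at most $e^{cm/3}$ differ by at least $e^{-2cm/3}$. By (\ref{approx}), all short closed walks in $\G_m$ therefore have the same frequency of $w$.

Let $\Gamma_m$ be a shortest closed walk in $\G_m$. By Lemma \ref{lem:bq}, both $\Gamma_m$ and $\Gamma_{m+1}$ define short closed walks in $\G_m$. So $\mathrm{fr}_{\Gamma_m}(w)$ is constant for $m\ge Kn$, and by (\ref{approx}) it equals $\mu[w]$. Since $\mu[w]>0$ by minimality,
\begin{equation}\label{lower}
\mu[w]\ge1/g(Kn)\qquad\text{and}\qquad p(n)\le g(Kn)=e^{o(n)}.
\end{equation}

A simple cycle in $\G_{Kn}$ has length at most $p(Kn)$, so by (\ref{lower}) it is short when $n$ is large. Hence its frequency of $w$ is $\mu[w]$. The frequency of $w$ in a closed walk is the proportion of its edges that end with $w$, and the edges of any closed walk can be partitioned into simple cycles. This proves the first assertion.

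The second assertion follows from (\ref{lower}), because $B(x,\delta)$ contains a two-sided cylinder of length $O(\log(1/\delta))$.
\end{proof}

\subsection{Cycles of linear length}
The next proposition improves the subexponential bound of Lemma \ref{lem:bq} to a linear bound along a subsequence. Put
$$H_n=-\sum_{w\in\L_n}\mu[w]\log\mu[w].$$

\begin{proposition}\label{prop:linear}
For all large $n$,
\begin{equation}\label{entropy}
g(n)\,(H_{Kn}-H_{Kn-1})\le H_{Kn}-H_n.
\end{equation}
Consequently, $\liminf g(n)/n<\infty$ and $\liminf p(n)/n<\infty$.
\end{proposition}
\begin{proof}
We first claim that a walk of length $g(n)$ in $\G_{Kn}$ is determined by its initial and final vertices. Suppose that two distinct such walks have the same endpoints. Close both of them with the same return path. By Lemma \ref{lem:exact}, each word of $\L_n$ is the suffix of equally many edges in the two walks. This remains true after we delete their common initial edges.

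The two walks now start at the same vertex, whose suffix of length $n-1$ we call $w$. Their first edges end with $wb$ and $wb'$, where $b\ne b'$. So some later edge of the second walk ends with $wb$, and the initial vertex of that edge ends with $w$. Up to that vertex, the suffixes of the second walk trace a closed walk in $\G_n$ of positive length less than $g(n)$. This contradiction proves the claim.

Let $Q$ be the greatest common divisor of the lengths of the closed walks in $\G_{Kn}$. By Lemma \ref{lem:exact}, $Q\mu[w]$ is a positive integer for every $w\in\L_n$. Hence $H_n\le\log Q$. The vertices of $\G_{Kn}$ split into $Q$ cyclic classes, and every edge goes from one class to the next.

Let $(Z_j)$ be the stationary Markov chain on the vertices of $\G_{Kn}$ in which each edge $v\in\L_{Kn}$ has probability $\mu[v]$. Its entropy per step is $H_{Kn}-H_{Kn-1}$. By the claim,
$$g(n)(H_{Kn}-H_{Kn-1})=H(Z_1,\dots,Z_{g(n)}\mid Z_0)=H(Z_{g(n)}\mid Z_0).$$
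The cyclic class of $Z_{g(n)}$ is uniformly distributed on $Q$ values, and it is determined by $Z_0$. Therefore
$$H(Z_{g(n)}\mid Z_0)\le H(Z_{g(n)})-\log Q\le H_{Kn}-H_n.$$
This proves (\ref{entropy}).

The increments $H_j-H_{j-1}$ are non-increasing, so (\ref{entropy}) gives
$$H_{K^2n}-H_{Kn}\le K^2n\,(H_{Kn}-H_{Kn-1})\le\frac{K^2n}{g(n)}\,(H_{Kn}-H_n).$$
Suppose that $g(n)\ge2K^2n$ for all large $n$. Then the differences $H_{K^{j+1}}-H_{K^j}$ decay geometrically, and $(H_n)$ is bounded. But $X$ is minimal and infinite, so $\mu$ has no atoms and $H_n\to\infty$. Hence $g(n)<2K^2n$ for infinitely many $n$. Since $g$ is non-decreasing, (\ref{lower}) gives $p(\lfloor n/K\rfloor)<2K^2n$ for all large such $n$.
\end{proof}

\subsection{Well separated periodic orbits}

\begin{proposition}\label{prop:gap}
Let $1<\rho<2$. There are arbitrarily small $\delta>0$ for which some periodic orbit within $\delta$ of $X$ has all its distinct points more than $\delta^{1/\rho}$ apart.
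\end{proposition}
\begin{proof}
By Proposition \ref{prop:linear} and Remark \ref{rem:walk}, there is a constant $A$ with the following property. For some arbitrarily large numbers $s_0$, there is a periodic orbit $\O_0$ within $e^{-s_0}$ of $X$ whose period is at most $As_0$. Fix $\rho_1\in(\rho,2)$ and put $s_j=s_0\rho_1^{-j}$.

Suppose that we have found a periodic orbit $\O_j$ within $e^{-s_j}$ of $X$, with period at most $2^{-j}As_0$. The period is at least one, so $2^j\le As_0$, and
\begin{equation}\label{large}
s_j\ge s_0(As_0)^{-\log_2\rho_1}.
\end{equation}
Since $\rho_1<2$, the right side tends to infinity with $s_0$.

If the distinct points of $\O_j$ are more than $e^{-s_j/\rho}$ apart, we stop and take $\delta=e^{-s_j}$. Otherwise, two of its points are $e^{-s_j/\rho}$-close. They cut $\O_j$ into two segments, each of which is a periodic $e^{-s_j/\rho}$-pseudo-orbit. Apply (H2) to the shorter one. We obtain a periodic orbit $\O_{j+1}$ with at most half the period of $\O_j$, which lies within
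$$e^{-s_j}+Ce^{-s_j/\rho}\le e^{-s_{j+1}}$$
of $X$. This inequality holds by (\ref{large}) when $s_0$ is large. The periods decrease, so the process stops. By (\ref{large}), the resulting $\delta$ tends to zero as $s_0\to\infty$.
\end{proof}

\section{Periodicity of maximizing measures}\label{sec:proof}

We now combine the three preceding sections.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $F=\phi+\psi$ satisfy the conclusions of Lemmas \ref{lem:stable} and \ref{lem:lock}, and that of Lemma \ref{lem:avoid} for all rational $\e>0$. Let $\mu$ be its unique maximizing measure, and suppose that the support $X$ of $\mu$ is hyperbolic.

The function $G=F-\beta(F)$ satisfies (\ref{normal}). By Lemma \ref{lem:bounded}, every invariant measure on $X$ is maximizing, and so equals $\mu$. Thus $X$ is uniquely ergodic, and it is minimal because $\mu$ has full support. If $X$ is finite, part (1) is trivial and part (2) follows from Lemma \ref{lem:lock}. Assume from now on that $X$ is infinite.

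Let $0<\gamma<\alpha(X)$. By Proposition \ref{prop:loss}, every periodic orbit $\O$ within $\delta$ of $X$ has $\ell(\nu_\O)\le C\delta^{1+\gamma}$. By Lemma \ref{lem:stable}, $X$ is rigid. Part (1) now follows from Proposition \ref{prop:linear}.

For part (2), suppose that $r<2+2\alpha(X)$. We derive a contradiction. Choose $\gamma<\alpha(X)$, $\rho\in(1,2)$ and a rational $\e>0$ such that
$$r+4\e<\rho(1+\gamma).$$
Take $\delta$ very small and $\O$ as in Proposition \ref{prop:gap}. Let $L$ be a Lipschitz constant for $T$ and $T^{-1}$, and let $k$ be the least integer with $2(L+1)e^{-k}\le\delta^{1/\rho}$. Then $\delta\le Ce^{-\rho k}$, and hence
\begin{equation}\label{cheap}
\ell(\nu_\O)\le Ce^{-\rho(1+\gamma)k}<e^{-(r+4\e)k}.
\end{equation}

Let $x\in X$. By Lemma \ref{lem:exact}, $\mu(B(x,e^{-k}))\ge e^{-\e k/2}$. By (B1) and (B2), some $\chi\in\U_k$ whose support meets this ball satisfies $\mu(\chi)\ge ce^{-\e k/2}\ge e^{-\e k}$. Lemma \ref{lem:avoid} and (\ref{cheap}) force $\nu_\O(\chi)>0$. We conclude that every point of $X$ is within $2e^{-k}$ of $\O$.

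Take $x\in X$ and $y\in\O$ with $|x-y|\le2e^{-k}$. Some $y'\in\O$ satisfies $|Tx-y'|\le2e^{-k}$, and then
$$|y'-Ty|\le2(L+1)e^{-k}\le\delta^{1/\rho}.$$
By the separation of $\O$, we have $y'=Ty$. The same argument applies to $T^{-1}$. By induction, $|T^jx-T^jy|\le2e^{-k}$ for all integers $j$, and (H1) gives $x=y$. So $X$ contains a periodic point, which is impossible since $X$ is minimal and infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The support $X$ of any invariant measure lies in $\Omega$. It is therefore hyperbolic, with $\alpha(X)\ge\alpha(\Omega)>0$. The set of locked potentials is open in $C^r(M)$ by definition. It is prevalent by Theorem \ref{thm:B}(2), and hence dense.
\end{proof}

\section{Axiom A flows}\label{sec:flow}

In this section we prove Theorem \ref{thm:C}. We write the support of the maximizing measure as a suspension flow, and apply Sections \ref{sec:loss} and \ref{sec:rigid} to the return map. We refer to \cite{fh} for the basic theory of hyperbolic flows. We also use Bowen's theorem that minimal subsets of nonsingular basic sets of Axiom A flows are one-dimensional \cite{bow}.

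\subsection{Random potentials for flows}
Choose $\eta>0$, finitely many smooth closed discs $D_i$ transverse to the flow, and open discs $D_i'$ with closure in the interior of $D_i$, such that:
\begin{itemize}
\item the map $(y,t)\mapsto\theta_ty$ embeds $D_i\times[-\eta,\eta]$;
\item every nonsingular non-wandering orbit meets some $D_i'$.
\end{itemize}
Fix a nonzero smooth function $b:\R\to[0,1]$ supported in $(-\eta,\eta)$. If $h$ is a function on $D_i$ that vanishes near the boundary, define $\widetilde h(\theta_ty)=h(y)b(t)$ on the flow box, and $\widetilde h=0$ elsewhere.

For small $k$ let $\B_k=\U_k$. For large $k$, let $\B_k$ consist of $\U_k$ together with the functions $\widetilde{\chi|_{D_i}}$, where $\chi\in\U_k$ has support meeting $D_i'$. Properties (B1) and (B2) hold, so the results of Section \ref{sec:random} apply.

\subsection{Proof of Theorem \ref{thm:C}}
As before, it suffices to show that $F=\phi+\psi$ is almost surely locked. Its unique maximizing measure $\mu$ is ergodic. So its support $X$ is a hyperbolic singularity or lies in a nonsingular basic set. By Lemma \ref{lem:lock}, it is enough to reach a contradiction when $X$ is neither a singularity nor a closed orbit.

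The closing lemma for flows gives (\ref{closing}) for the map $\theta_1$ and the function $\int_0^1F\circ\theta_t\,dt-\beta(F)$. The proof of Lemma \ref{lem:bounded} uses hyperbolicity only through that inequality. So every flow-invariant measure on $X$ is maximizing, and $X$ is uniquely ergodic and minimal.

The set $X$ meets some $D_i'$. By Bowen's theorem, $X\cap D_i$ is totally disconnected. Hence there is an open set $S\subset D_i'$ such that $Y=X\cap S=X\cap\overline S$ is nonempty. By minimality, all orbits in $X$ return to $Y$ in bounded time. Since $X$ avoids the boundary of $S$, the first return time $\tau$ and the first return map $T$ to $S$ are smooth near $Y$.

The set $Y$ is minimal and hyperbolic for $T$, and it has a unique invariant measure $\bar\mu$. By unique ergodicity, $S_n\tau/n\to\bar\mu(\tau)$ uniformly on $Y$. The rates (\ref{rates}) for $T$ are therefore those of the flow multiplied by $\bar\mu(\tau)$, up to an arbitrarily small error. Thus $\alpha(Y)\ge\alpha$.

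Near $Y$, define the $C^2$ function
$$G(y)=\int_0^{\tau(y)}\big(F(\theta_ty)-\beta(F)\big)\,dt.$$
Let $\bar\nu$ be either $\bar\mu$ or a periodic measure of $T$ near $Y$, and let $\nu$ be the corresponding flow-invariant measure. For $h$ supported in $S$,
\begin{equation}\label{kac}
\ell(\nu)=-\frac{\bar\nu(G)}{\bar\nu(\tau)},\qquad\nu(\widetilde h)=\frac{\bar\nu(h)}{\bar\nu(\tau)}\int b(t)\,dt.
\end{equation}
The first identity shows that $G$ satisfies (\ref{normal}) on $Y$. Fix $0<\gamma<\alpha$. By Proposition \ref{prop:loss}, $\ell(\nu)\le C\delta^{1+\gamma}$ whenever $\bar\nu$ is carried by a periodic orbit within $\delta$ of $Y$.

Let $\zeta$ be a Lipschitz function supported in $S$ and equal to one near $Y$. By (\ref{kac}),
$$\bar\nu(h)=\nu\big(\widetilde{\zeta h}\big)\big/\nu\big(\widetilde\zeta\,\big)$$
for every Lipschitz $h$, and the denominator is bounded below. Hence $W(\bar\nu,\bar\mu)\le CW(\nu,\mu)$. By Lemma \ref{lem:stable}, $Y$ is rigid. It is also infinite, so the results of Section \ref{sec:rigid} apply to it.

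Now choose $\gamma$, $\rho$, $\e$, $\delta$, $\O$ and $k$ for $(T,Y)$ as in the proof of Theorem \ref{thm:B}. The flow-invariant measure $\nu$ corresponding to $\O$ satisfies $\ell(\nu)<e^{-(r+4\e)k}$. As in that proof, for each $y\in Y$ there is $\chi\in\U_k$, supported within $2e^{-k}$ of $y$, with $\bar\mu(\chi)\ge ce^{-\e k/2}$. By (\ref{kac}), the function $\widetilde{\chi|_{D_i}}\in\B_k$ has $\mu$-integral at least $e^{-\e k}$. By Lemma \ref{lem:avoid} it has positive $\nu$-integral, so $\O$ meets the support of $\chi$.

Thus $Y$ is within $2e^{-k}$ of $\O$. The last paragraph of the proof of Theorem \ref{thm:B} now gives a periodic point in $Y$, which is a contradiction. \qed

\end{document}
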